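\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\One}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\type}[1]{\langle #1\rangle}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ov}{ov}
\setlist{topsep=2pt,itemsep=1pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
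\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Tight Hardness of Dominant Strategy Mechanism Design\\ for XOS Valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to a constant factor, how well deterministic \emph{dominant-strategy incentive-compatible} (DSIC) mechanisms with bounded communication can approximate the welfare of XOS or subadditive bidders. With $m$ items, $N$ bidders and $2^\gamma$ bits of communication, where $\gamma \in [\log m, m]$, every such mechanism that is individually rational and makes no negative transfers has approximation ratio $\Omega(\min\{N, \sqrt{m/\gamma}\})$. This matches the better of the grand-bundle auction and the mechanism of Qiu and Weinberg. The best previous lower bound was $\Omega((m/\gamma)^{1/5})$, due to Qiu. For gross substitutes valuations we improve Qiu's bound from $\Omega((m/\gamma)^{1/7})$ to $\Omega((m/\gamma)^{1/4})$, already for weighted matroid rank valuations. The optimal exponent for that class remains open.

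Earlier lower bounds reduce to simultaneous algorithms, and so cannot pass the exponent $1/3$. We instead extract from the mechanism a system of menus fixed by one round of messages, and use an equilibrium argument to choose the valuations after these menus are known.
\end{abstract}

\section{Introduction}

A combinatorial auction divides $m$ items among $N$ bidders. Bidder $i$ privately knows a monotone valuation $v_i$ on sets of items, and the designer wants disjoint bundles $S_1, \dots, S_N$ with large welfare $\sum_i v_i(S_i)$. A valuation may take exponentially many bits to describe, so the designer can learn only a small part of it. The bidders also act in their own interest, so they must be given a reason to answer honestly.

For XOS and subadditive valuations, either requirement can be met on its own. Polynomial communication gives a constant approximation if the bidders cooperate~\cite{Feige09}, and the VCG mechanism gives optimal welfare if communication is free. Randomized mechanisms come close to meeting both: for XOS bidders the best known ratio is $O(\log\log m)$~\cite{RubinsteinS26}. Deterministic mechanisms are far behind. Their best known ratio is $O(\sqrt{m/\gamma})$ with $2^{O(\gamma)}$ communication~\cite{QiuW24}, which for polynomial communication saves only a factor of $\sqrt{\log m}$ over~\cite{DobzinskiNS10}. We show that for dominant strategy mechanisms no further improvement is possible.

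\subsection{Dominant Strategies and Simultaneous Algorithms}

A mechanism is \emph{truthful} if honest play is a best response to honest play by the others. It is \emph{dominant-strategy incentive-compatible} (DSIC) if honest play is a best response to every strategy of the others. The two notions differ for interactive protocols, where an opponent can condition later messages on what a bidder has already said~\cite{RubinsteinSTWZ21}.

Dobzinski, Ron and Vondr\'ak~\cite{DobzinskiRV22} used such contingent strategies to turn a deterministic DSIC mechanism into a simultaneous algorithm, and deduced an $m^{1-o(1)}$ lower bound for general valuations. Qiu~\cite{Qiu26} sharpened the reduction. With $2^\gamma$ communication, it gives the tight bound $\Omega(m/\gamma)$ for general valuations, $\Omega((m/\gamma)^{1/5})$ for XOS valuations, and $\Omega((m/\gamma)^{1/7})$ for gross substitutes (GS) valuations.

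Simultaneous algorithms attain a $\tilde O(m^{1/3})$-approximation for subadditive valuations~\cite{DobzinskiNO14}. As observed in~\cite{Qiu26}, a reduction to them therefore cannot show that the exponent $1/2$ is optimal, and whether it is optimal was left open.

\subsection{Results}

In the statements below, a \emph{DSIC mechanism} is deterministic, individually rational, and makes no negative transfers. The model is that of~\cite{Qiu26}, and all implied constants are absolute.

\begin{theorem} \label{thm:XOS}
Let $\gamma \in [\log m, m]$. A DSIC mechanism for $N$ bidders with XOS valuations that uses at most $2^\gamma$ communication has approximation ratio $\Omega(\min\{N, \sqrt{m/\gamma}\})$.
\end{theorem}

Selling all items as one bundle in a second-price auction is an $N$-approximation. Together with the mechanism of~\cite{QiuW24} (Fact~\ref{fact:QW}), this matches Theorem~\ref{thm:XOS}.

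\begin{corollary} \label{cor:tight}
There is a constant $C$ such that for $\gamma \in [C\log(mN), m]$, the best approximation ratio of a DSIC mechanism with $2^\gamma$ communication is $\Theta(\min\{N, \sqrt{m/\gamma}\})$, both for XOS and for subadditive valuations.
\end{corollary}

In particular, the answer for polynomial communication and $N = m$ is $\Theta(\sqrt{m/\log m})$. Deterministic DSIC mechanisms are thus polynomially weaker than simultaneous algorithms. Our second result concerns weighted matroid rank valuations, which are GS.

\begin{theorem} \label{thm:GS}
Let $\gamma \in [\log m, m]$. A DSIC mechanism for $N$ bidders with weighted matroid rank valuations that uses at most $2^\gamma$ communication has approximation ratio $\Omega(\min\{N^{1/3}, (m/\gamma)^{1/4}\})$.
\end{theorem}

With $N = m$ bidders, Theorems~\ref{thm:XOS} and~\ref{thm:GS} raise the exponents $1/5$ and $1/7$ of~\cite{Qiu26} to $1/2$ and $1/4$ over the same range of $\gamma$. We do not obtain a tight bound for GS or submodular valuations, where the exponent now lies between $1/4$ and $1/2$.

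\subsection{Technical Highlights}

\paragraph{Menus from One Round.}
We start as in~\cite{Qiu26}. We add a special item and find a round in which the bidders must say something about their value for it. From this round we extract a \emph{menu} of bundle prices for each bidder, which depends only on the messages of the others. These need not be the prices that the mechanism charges. Nevertheless, the bidders can afford an allocation of good welfare at these prices, and all but one of them can be given nearly most profitable bundles at the same time. Both proofs use only these two properties.

\paragraph{Choosing Valuations After the Messages.}
We would like to choose each valuation to exploit the menu that it faces. This is circular, since changing one valuation changes the other menus. However, menus depend only on messages, so we may freely replace a valuation by another with the same message. Suppose that one valuation can exploit a large random sample of menus. There are few messages, so by uniform convergence, the valuations sharing some one message can between them exploit a fresh menu. A Nash equilibrium of an auxiliary game arranges this for all bidders at once.

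\paragraph{XOS Valuations.}
Bidder $i$ is additive on a set $A_i \cup B$, up to a perturbation of constant size. Here $A_i$ is a private random set and $B$ is common to all bidders, and the bidder cannot tell them apart. To attain good welfare, menus must offer many items of $A_i$. A menu does not depend on $A_i$, so it then also offers a random item $J$ with comparable probability. For each sampled menu we add a clause that rewards $J$ together with a bundle offered by that menu. The clauses made for other samples need many items of $B$. So the bidder is forced to take either $J$ or a part of $B$, and only few bidders can do so at once.

\paragraph{Matroid Rank Valuations.}
Here groups of constantly many bidders share a hidden set of items, and we use matroids in the style of~\cite{BalcanH11}. If a menu sells a part of the hidden set cheaply, we can force the bidder to take a random item of that part. Hence the typical menu sells a constant fraction of the hidden set only at high prices, and we place the bidder's value exactly there.

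\subsection{Related Work}

\paragraph{Dominant Strategy Lower Bounds.}
The closest work is~\cite{Qiu26}. The special item, the search for an informative node, and the use of threshold types to obtain utility guarantees all come from there, and build on~\cite{DobzinskiRV22}. Lemmas~\ref{lem:node}--\ref{lem:guarantee} adapt these arguments. One change is needed for a tight bound: our special item is only twice as valuable as the other items, whereas in~\cite{Qiu26} the factor grows with the approximation ratio. Passing to a more valuable copy of a valuation to turn affordability into profit is a form of Qiu's amplification. The principle that DSIC mechanisms are close to simultaneous is from~\cite{DobzinskiRV22}.

\paragraph{Menus and Restricted Mechanisms.}
Lower bounds through menus originate with Dobzinski~\cite{Dobzinski11,Dobzinski16}. Bounds with exponent $1/2$ were known for truthful mechanisms limited to value queries~\cite{Dobzinski11} and for maximal-in-range mechanisms~\cite{QiuW24}. Theorem~\ref{thm:XOS} restricts neither the messages nor the allocation rule.

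\paragraph{Other Ingredients.}
Hiding private items among shared ones is standard in simultaneous lower bounds~\cite{DobzinskiNO14,DobzinskiRV22}. The sampling step in Lemma~\ref{lem:equilibrium} is the Occam's razor argument of learning theory~\cite{BlumerEHW87}. Lemma~\ref{lem:matroid} is a version of the Balcan--Harvey construction~\cite{BalcanH11}, and we break ties as in the isolation lemma~\cite{MulmuleyVV87}.

\section{Preliminaries}

Logarithms are binary. Valuations are monotone and vanish on $\emptyset$. For a vector $W$ indexed by items, $W(S) = \sum_{j \in S} W_j$. We write $\OPT$ for the optimal welfare. A mechanism has approximation ratio $\eta \geq 1$ if its welfare is always at least $\OPT/\eta$.

\subsection{Communication Model}

A protocol is a finite rooted tree. At each internal node the bidders simultaneously broadcast messages, and distinct tuples of messages lead to distinct children. Each leaf specifies an allocation and payments. If every transcript has at most $\Gamma$ bits, then a path contains at most $\Gamma$ nodes with more than one child, and a bidder has at most $2^{\Gamma+1}$ possible messages at any node. We use nothing else about communication.

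As in~\cite{Qiu26}, all values lie in
\[
    \calR \quad = \quad \{2^{s/2} t/m : s \in \Z,\ \abs{s} \leq 2^m,\ t \in \Z,\ 0 \leq t \leq m^5\} \enspace ,
\]
so that a value takes $O(m)$ bits. Note that $2^s t \in \calR$ for integers $\abs{s} \leq 2^{m-1}$ and $0 \leq t \leq m^4$.

\subsection{Mechanisms and Valuation Classes}

A strategy of a bidder specifies a message at every node. A mechanism prescribes a strategy for each valuation, and a run in which all bidders follow their prescriptions is \emph{truthful}. Utility is value minus payment. The mechanism is DSIC if each prescribed strategy maximizes utility against all strategies of the other bidders. It is \emph{individually rational} (IR) if utilities in truthful runs are non-negative, and it makes \emph{no negative transfers} (NNT) if payments in truthful runs are non-negative.

A valuation is \emph{XOS} if it is a maximum of non-negative additive functions, called clauses. It is \emph{weighted matroid rank} if $v(S) = \max\{W(I) : I \subseteq S \text{ independent}\}$ for some matroid and non-negative weights $W$. Both classes are closed under scaling and under adding a new item with an additive value. Weighted matroid rank valuations are GS, and XOS valuations are subadditive.

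\begin{fact}[\cite{QiuW24}] \label{fact:QW}
For $k = \Omega(\log m)$, there is a maximal-in-range $O(\sqrt{m/k})$-approximation for subadditive valuations that asks each bidder $2^{O(k)}$ simultaneous value queries.
\end{fact}

With VCG payments this one-round mechanism is DSIC, IR and NNT. Taking $k$ to be a small constant multiple of $\gamma$ gives the upper bound in Corollary~\ref{cor:tight}.

\section{From DSIC Mechanisms to Menus}

\begin{definition}[Menu]
A \emph{menu} on a set of items $M$ is a monotone function $P : 2^M \to [0, \infty]$ with $P(\emptyset) = 0$. The \emph{profit} of $S$ for a valuation $v$ is $v(S) - P(S)$. A set is \emph{affordable} if its profit is non-negative, and it is a \emph{near-demand} if its profit is within $1$ of the maximum.
\end{definition}

\begin{definition}[Menu System]
Let $\calV$ be a finite set of valuations on $M$. An \emph{$(\eta, V, \Gamma)$-menu system} for $n$ bidders consists of maps $\xi_1, \dots, \xi_n$ from $\calV$ to sets of at most $2^{\Gamma+1}$ messages, and a menu for each bidder $i$ and each tuple $z_{-i}$ of messages of the others. On a profile $(v_1, \dots, v_n) \in \calV^n$, bidder $i$ faces the menu for $z_{-i} = (\xi_{i'}(v_{i'}))_{i' \neq i}$. Every profile must satisfy:
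\begin{itemize}
    \item[(F)] There is an allocation in which all bidders but at most one receive near-demands.
    \item[(W)] There is an allocation of affordable sets with welfare at least $\OPT/\eta - 3V$.
\end{itemize}
\end{definition}

\begin{proposition} \label{prop:menus}
Let $m$ be sufficiently large, let $\Gamma \leq 2^{m/2}$, and let $M \subseteq [m-1]$. Let $n, \eta, V, Q$ be positive integers with $63\eta^2 VQ \leq m^4$. Fix either the XOS or the weighted matroid rank class. Let $\calV \ni 0$ be a set of valuations on $M$ from this class whose values are multiples of $1/Q$ and at most $V$. Suppose that the class has a DSIC mechanism for $N \geq n+1$ bidders and $m$ items with ratio $\eta$ and communication $\Gamma$. Then $\calV$ has an $(\eta, V, \Gamma)$-menu system for $n$ bidders.
\end{proposition}

The rest of this section proves the proposition. Call item $m$ the special item $\dagger$. For $v \in \calV$, a multiple $h \in [2V, 62\eta^2V]$ of $1/Q$, and an integer \emph{scale} $s$ with $\abs{s} \leq 2^{m-1}$, define the \emph{type}
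\[
    \type{v,h}_s(S) \quad = \quad 2^s Q \big(v(S \cap M) + h \cdot \One(\dagger \in S)\big) \enspace .
\]
Types belong to the class and have values in $\calR$. Every type values $\dagger$ at least twice as much as all other items together. Let $\calT_q$ be the set of types with $\abs{s} \leq q$.

\subsection{Finding an Informative Node}

\begin{lemma} \label{lem:node}
There are a node $\calN$, a bidder $i^\dagger$, an integer $q$, a scale $\sigma \in [-q,q]$, and types $u, u' \in \calT_q$ with the following properties. Every profile from $\calT_q$ reaches $\calN$. Bidder $i^\dagger$ sends different messages at $\calN$ with $u$ and with $u'$. Both types value $\dagger$ in $2^\sigma Q \cdot [10\eta V, 40\eta V)$.
\end{lemma}
\begin{proof}
Start at the root with $q = 2^{m-1}$, and maintain that all profiles from $\calT_q$ reach the current node. If some bidder sends different messages there for two types in $\calT_{q-m}$, stop. Otherwise all profiles from $\calT_{q-m}$ go to the same child. Move to it, and decrease $q$ by $m$ if there was more than one child. Throughout, $q \geq 2^{m-1} - m\Gamma \geq m$.

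We never reach a leaf. Indeed, if one bidder has $\type{0,62\eta^2V}_0$ and the others have $\type{0,2V}_0$, then the approximation guarantee awards $\dagger$ to that bidder, who could be anyone. So we stop at some node $\calN$ because of some bidder $i^\dagger$.

Any two types in $\calT_{q-m}$ are joined within $\calT_{q-m}$ by steps that change $v$, change $h$ by $1/Q$, or change $s$ by $1$. Each step changes the value of $\dagger$ by a factor of at most $2$. Hence $i^\dagger$ sends different messages for two types $u, u' \in \calT_{q-m}$ that value $\dagger$ in $[H, 2H]$, where $H$ is the value of $u$ for $\dagger$. Choose $\sigma$ with $H \in 2^\sigma Q \cdot [10\eta V, 20\eta V)$. It differs from the scale of $u$ by at most $\log(10\eta) \leq m$, so $\abs{\sigma} \leq q$.
\end{proof}

From now on we measure money in units of $2^\sigma Q$ and write $\type{v,h}$ for $\type{v,h}_\sigma$. A \emph{message} means a message at $\calN$. Before $\calN$, each bidder behaves identically for all types in $\calT_q$. We call $\type{0,2V}$ the \emph{idle} type.

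\begin{lemma} \label{lem:signal}
For all $i \neq i^\dagger$ and $v \in \calV$, bidder $i$ sends different messages with $\type{v,2V}$ and $\type{v,62\eta^2V}$.
\end{lemma}
\begin{proof}
Let all bidders other than $i$ and $i^\dagger$ be idle. First give $i$ the type $\type{v,2V}$. With type $\type{0,4\eta V}$, bidder $i^\dagger$ must win $\dagger$, since otherwise the welfare is at most $3V$. By IR the payment is at most $4\eta V$. By imitating this type, $u$ can earn at least $u(\{\dagger\}) - 4\eta V > u(\{\dagger\})/2$. This exceeds the value of $u$ for all other items, so by NNT, $u$ also wins $\dagger$. By IR it pays at most $\frac32 u(\{\dagger\}) < 60\eta V$. The same holds for $u'$.

Let $w = \type{0,60\eta V}$. The message of $i^\dagger$ with $w$ differs from that with $u$ or that with $u'$, say with $u$. If $i$ has type $\type{v,62\eta^2V}$ and $i^\dagger$ has type $w$, then $i$ must win $\dagger$, since otherwise the welfare is at most $61\eta V$. In this run $w$ has utility at most $0$.

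Suppose that the two types of $i$ send the same message. Then $i$ can send it, continue as $\type{v,2V}$ if $i^\dagger$ sent the message of $u$, and continue as $\type{v,62\eta^2V}$ otherwise. Against this strategy, $w$ earns at most $0$ by playing truthfully and a positive amount by imitating $u$. This contradicts DSIC.
\end{proof}

\subsection{Constructing the Menus}

Choose $n$ \emph{active} bidders other than $i^\dagger$, number them $1, \dots, n$, and keep all others idle. Let $\xi_i(v)$ be the message of bidder $i$ with type $\type{v,2V}$. By Lemma~\ref{lem:signal}, there is a least $h$ such that the message of $\type{v,h+1/Q}$ is not $\xi_i(v)$. Call $\type{v,h}$ the \emph{critical} type of $v$ for bidder $i$. Its message is $\xi_i(v)$.

Fix $i$ and $z_{-i}$. Consider all truthful runs in which the active bidders have types of scale $\sigma$ and those other than $i$ send $z_{-i}$. For nonempty $S \subseteq M$, let $P(S)$ be the least payment of $i$ in such a run in which $i$ receives a superset of $S$, or $\infty$ if there is none. Let $P(\emptyset) = 0$. By NNT this is a menu, and we assign it to $(i, z_{-i})$.

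\begin{lemma} \label{lem:guarantee}
In each of these runs in which $i$ has the critical type of $v$, the utility of $i$ is at least $\max_{S \subseteq M} \{v(S) - P(S)\} - 1$.
\end{lemma}
\begin{proof}
Let $\type{v,h}$ be the critical type and let $u_{-i}$ be the types of the others. For $S = \emptyset$ the bound follows from IR. Otherwise, assume $P(S) < \infty$, and let $(u'_i, u'_{-i})$ be a profile attaining $P(S)$. One of the types $\type{v,h}$ and $\type{v,h+1/Q}$ sends a different message from $u'_i$. Call it $x$.

Each other bidder sends the same message under $u_{-i}$ and $u'_{-i}$. So these bidders can continue as $u_{-i}$ if $i$ sends the message of $x$, and as $u'_{-i}$ otherwise. Against these strategies, $x$ earns at least $v(S) - P(S)$ by imitating $u'_i$. By DSIC, it earns at least this much in the truthful run on $(x, u_{-i})$. Finally, $\type{v,h}$ can imitate $x$ against $u_{-i}$ and earn at most $1/Q$ less than $x$ does.
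\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:menus}]
Fix $(v_1, \dots, v_n)$, and let $P_1, \dots, P_n$ be the menus that the bidders face.

For (F), run the mechanism on the critical types, which send the messages $\xi_i(v_i)$. Let $D_i$ be the part of $M$ given to $i$. Bidder $i$ pays at least $P_i(D_i)$. If $i$ does not win $\dagger$, then the utility of $i$ is at most $v_i(D_i) - P_i(D_i)$, so $D_i$ is a near-demand by Lemma~\ref{lem:guarantee}.

For (W), run the mechanism on the types $\type{v_i,2V}$. Discard the bundle containing $\dagger$, which loses at most $3V$. By IR, each remaining bidder $i$ receives a set $S_i \subseteq M$ at a payment between $P_i(S_i)$ and $v_i(S_i)$.
\end{proof}

\section{Choosing Valuations After the Messages}

Fix a menu system for $\calV$.

\begin{definition}[Test]
A \emph{test} consists of a finitely supported random \emph{state} $\omega$, a \emph{signal} $\theta_i = \theta_i(\omega)$ for each bidder, a nonempty set $\calV(\theta) \subseteq \calV$ for each possible signal $\theta$, and a \emph{score} $\varphi_i(v, P, \omega) \in [0,1]$ for each bidder $i$, valuation $v$ and menu $P$.
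\end{definition}

Suppose that each bidder $i$ picks a message $z_i \in \xi_i(\calV(\theta_i))$. Write $P_i$ for the menu assigned to $(i, z_{-i})$, and define the \emph{cell} $\calC_i = \{v \in \calV(\theta_i) : \xi_i(v) = z_i\}$. On every profile in $\calC_1 \times \dots \times \calC_n$, the bidders face the same menus $P_1, \dots, P_n$. We may therefore apply (F) and (W) to valuations chosen from the cells with knowledge of $\omega$ and the menus.

\begin{lemma} \label{lem:equilibrium}
For every test and integer $k \geq 1$, each $z_i$ can be chosen as a function of $\theta_i$ and independent private randomness so that for every bidder $i$ and possible signal $\theta$,
\[
    \E\Big[\max_{v \in \calC_i} \varphi_i(v, P_i, \omega) \,\Big\vert\, \theta_i = \theta\Big] \quad \geq \quad \E\bigg[\max_{v \in \calV(\theta)} \frac{1}{k} \sum_{\ell=1}^k \varphi_i(v, P^\ell, \omega^\ell)\bigg] - \sqrt{\Gamma/k} \enspace .
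\]
Here the \emph{samples} $(P^\ell, \omega^\ell)$ are independent draws of $(P_i, \omega)$ conditioned on $\theta_i = \theta$.
\end{lemma}
\begin{proof}
Consider the finite Bayesian game in which player $i$ observes $\theta_i$, chooses $z_i \in \xi_i(\calV(\theta_i))$, and receives $g_i(z_i, P_i, \omega) = \max_{v \in \calC_i} \varphi_i(v, P_i, \omega)$. By Nash's theorem it has a mixed Bayes--Nash equilibrium, which we use to choose the messages.

Fix $i$ and $\theta$. Given $\theta_i = \theta$, the pair $(P_i, \omega)$ is independent of $z_i$. For $z \in \xi_i(\calV(\theta))$, let $\bar g(z) = \E[g_i(z, P_i, \omega) \mid \theta_i = \theta]$, and let $\hat g(z)$ be the average of $g_i(z, P^\ell, \omega^\ell)$ over the samples. By the equilibrium condition, the left side of the lemma is $\max_z \bar g(z)$. There are at most $2^{\Gamma+1}$ messages, so Hoeffding's maximal inequality gives
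\[
    \E\Big[\max_z \big(\hat g(z) - \bar g(z)\big)\Big] \quad \leq \quad \sqrt{\ln(2^{\Gamma+1})/(2k)} \quad \leq \quad \sqrt{\Gamma/k} \enspace .
\]
Finally, the average score of any $v \in \calV(\theta)$ on the samples is at most $\hat g(\xi_i(v))$.
\end{proof}

\section{Hardness for XOS Valuations}

We now prove Theorem~\ref{thm:XOS}. We may assume that $\min\{N, \sqrt{m/\gamma}\}$ exceeds a large constant. Then $m$ is large and $\Gamma = \lfloor 2^\gamma \rfloor \leq 2^{m/2}$. Set
\begin{gather*}
    n = \min\{N-1, \lfloor \sqrt{m/\gamma} \rfloor\}, \qquad \alpha = \lfloor (m-1)/(n+1) \rfloor, \qquad M = [(n+1)\alpha], \\
    k = n^2\Gamma, \qquad t = 1001 + \lceil 8\ln(k^2 n) \rceil, \qquad L = \lceil \log_4 n \rceil \enspace .
\end{gather*}
Then $t = O(\gamma)$ and $\alpha = \Omega(n\gamma)$. We must show that the ratio $\eta$ is $\Omega(n)$, so we may assume that $\eta$ is an integer and at most $n$.

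\subsection{The Hard Distribution}

For $r \in \{0, \dots, L\}$, let $c_r = 2 - 2^{-r}$, and let $\pi_r = \pi_0 4^{-r}$ with $\sum_r \pi_r = 1$. Let $Q = 2^{L+1}\alpha$ and $V = 4\alpha + 2011$. For $G \subseteq M$ of size $2\alpha$, let $\calV(G,r)$ be the set of XOS valuations $v$ whose values are multiples of $1/Q$ and satisfy
\[
    c_r\abs{S \cap G} \quad \leq \quad v(S) \quad \leq \quad c_r\abs{S \cap G} + 2011 \qquad \text{for all } S \subseteq M \enspace .
\]
Let $\calV$ be the union of these sets and the zero valuation. Since $\eta^2 VQ = O(n^{5/2}\alpha^2) = O(m^{5/2})$, Proposition~\ref{prop:menus} gives a menu system for $\calV$. We apply Lemma~\ref{lem:equilibrium} to the following test.
\begin{enumerate}
    \item Draw a uniform $\alpha$-subset $B$ of $M$.
    \item Independently given $B$, draw uniform $\alpha$-subsets $A_1, \dots, A_n$ of $M \setminus B$, a uniform item $J \in M \setminus B$, and \emph{levels} $r_1, \dots, r_n$ with distribution $\pi$.
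    \item Let $G_i = A_i \cup B$. The signal of bidder $i$ is $(G_i, r_i)$.
    \item The score $\varphi_i(v, P, \omega)$ is the minimum, over near-demands $D$ of $v$ under $P$, of
    \[
        w(D) \quad = \quad \tfrac12 \abs{D \cap B}/\alpha + \tfrac12 \One(J \in D) \enspace .
    \]
\end{enumerate}
Given the signal of bidder $i$, the set $B$ is a uniform $\alpha$-subset of $G_i$. Given $B$, the four variables $P_i$, $A_i$, $r_i$ and $J$ are independent.

For a menu $P$, a coefficient $c \in [1,2]$ and a set $G$, define
\begin{align*}
    U(G) \quad &= \quad \max_{S \subseteq M} \{c\abs{S \cap G} - P(S)\} \enspace , \\
    \reg_G(S) \quad &= \quad U(G) - \big(c\abs{S \cap G} - P(S)\big) \enspace , \\
    a(G) \quad &= \quad \min\{\abs{S \cap G} : \reg_G(S) \leq 10\} \enspace .
\end{align*}
We call $\reg_G(S)$ the \emph{regret} of $S$. Let $a_i$ be $a(G_i)$ for the menu $P_i$ and the coefficient $c_{r_i}$. We will use (F) to show that $\sum_i \E[a_i]$ is small, and then use this sum to bound the welfare in (W).

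\subsection{Steering the Demand}

\begin{lemma} \label{lem:steer}
Fix a signal $(G,r)$ and let $c = c_r$. Let $(S^\ell, j^\ell)_{\ell \in I}$ be a finite family such that $j^\ell \in S^\ell \subseteq M$ and each $R^\ell = S^\ell \cap G$ has at least $1000$ items. Then some $v \in \calV(G,r)$ has the following property. Let $P$ be any menu under which some $S^\ell$ has regret at most $\Delta \leq 9$, and let $D$ be a near-demand of $v$ under $P$. Then $\reg_G(D) \leq \Delta + 1$, and for some $\ell' \in I$,
\[
    j^{\ell'} \in D, \qquad \abs{R^{\ell'} \setminus D} \leq 0.01\abs{R^{\ell'}}, \qquad \abs{D \cap G} \leq 1.01\abs{R^{\ell'}} \enspace .
\]
\end{lemma}
\begin{proof}
Since $Q \geq \abs{R^\ell}$, we can choose weights $\rho^\ell$ supported on $R^\ell$ that are multiples of $1/Q$, sum to $2000$, and are each at least $1000/\abs{R^\ell}$. Let $v$ be the maximum of the clause $c\abs{S \cap G}$ and the clauses
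\[
    x^\ell(S) \quad = \quad c\abs{S \cap R^\ell} + \rho^\ell(S) + 11 \cdot \One(j^\ell \in S) \qquad (\ell \in I) \enspace .
\]
Then $v \in \calV(G,r)$. For every $\ell'$ and every $D$ of finite price,
\begin{equation} \label{eq:bracket}
    x^{\ell'}(D) - P(D) = U(G) + 2011 - \Big[\reg_G(D) + c\abs{(D \cap G) \setminus R^{\ell'}} + \rho^{\ell'}(R^{\ell'} \setminus D) + 11 \cdot \One(j^{\ell'} \notin D)\Big] .
\end{equation}
So the set $S^\ell$ has profit at least $U(G) + 2011 - \Delta$, and a near-demand $D$ has profit at least $U(G) + 2010 - \Delta > U(G)$. Hence $v(D) = x^{\ell'}(D)$ for some $\ell'$, and the bracket in~\eqref{eq:bracket} is at most $\Delta + 1 \leq 10$. Its four terms are non-negative, and bounding each of them gives the four claims.
\end{proof}

For any $B \subseteq G$, the conclusion of Lemma~\ref{lem:steer} implies
\begin{align}
    \abs{R^{\ell'} \cap B} \geq \abs{R^{\ell'}}/10 \quad &\implies \quad \abs{D \cap B} \geq \abs{D \cap G}/12 \enspace , \label{eq:tenth} \\
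    \abs{R^{\ell'} \cap B} \geq \abs{R^{\ell'}}/4 \quad &\implies \quad \abs{D \cap B} \geq \abs{D \cap G}/5 \enspace . \label{eq:quarter}
\end{align}

\begin{lemma} \label{lem:small}
$\sum_i \E[a_i] \leq 192\alpha + nt$.
\end{lemma}
\begin{proof}
Choose a valuation of maximum score in each cell and apply (F). Since $w$ is a probability measure on $M$ and at most one bidder misses a near-demand,
\begin{equation} \label{eq:two}
    \sum_i \max_{v \in \calC_i} \varphi_i(v, P_i, \omega) \quad \leq \quad 2 \enspace .
\end{equation}

We now bound each term from below. Given $P$, $B$ and $c$, call a set $G \supseteq B$ \emph{large} if $a(G) \geq t$. Call it \emph{open} if some $S$ with $\reg_G(S) \leq 9$ has $\abs{S \cap B} \geq \abs{S \cap G}/10$, and \emph{closed} otherwise. Let $S(G) \subseteq G$ be a set of regret $0$, chosen by a fixed rule. It exists because $P$ is monotone.

Fix a bidder $i$ and a signal $(G,r)$, and draw the $k$ samples of Lemma~\ref{lem:equilibrium}, with components $P^\ell, B^\ell, J^\ell$. We build two valuations by Lemma~\ref{lem:steer}. In each construction, whether $\ell \in I$ and the pair $(S^\ell, j^\ell)$ depend only on the signal and sample $\ell$, and $\abs{R^\ell} \geq t-1$. Say that the samples are \emph{separated} if $\abs{R^{\ell'} \cap B^\ell} \geq \abs{R^{\ell'}}/4$ for all $\ell' \in I$ and $\ell \neq \ell'$. The set $B^\ell$ is a uniform half of $G$, independent of sample $\ell'$. By Hoeffding's inequality for sampling without replacement, separation fails with probability at most $k^2 e^{-(t-1)/8} \leq 1/n$.

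\medskip\noindent\emph{First construction.}
Let $I$ consist of the samples for which $G$ is large and open. Let $S^\ell$ witness that $G$ is open, and let $j^\ell$ be any item of $S^\ell$. Then $\abs{R^\ell} \geq a(G) \geq t$.

Assume separation, let $\ell \in I$, and let $D$ be a near-demand under $P^\ell$. Lemma~\ref{lem:steer} with $\Delta = 9$ gives $\reg_G(D) \leq 10$ and an index $\ell'$. We have $\abs{R^{\ell'} \cap B^\ell} \geq \abs{R^{\ell'}}/10$, by openness if $\ell' = \ell$ and by separation otherwise. So~\eqref{eq:tenth} gives $\abs{D \cap B^\ell} \geq a(G)/12$, with $a(G)$ computed under $P^\ell$. Averaging also over the signal, the expected average score on the samples is at least
\begin{equation} \label{eq:open}
    \frac{\E[a_i \cdot \One(G_i \text{ is large and open})]}{24\alpha} - \frac1n \enspace .
\end{equation}

\medskip\noindent\emph{Second construction.}
Put $\ell$ in $I$ if $J^\ell \notin G$ and there is $e \in G \setminus B^\ell$ such that, for sample $\ell$, the set $G' = (G \setminus \{e\}) \cup \{J^\ell\}$ is large and closed and $J^\ell \in S(G')$. In that case let $S^\ell = S(G')$ and $j^\ell = J^\ell$, so that $\abs{R^\ell} \geq t-1$. Replacing $G$ by $G'$ changes each $c\abs{S \cap G}$ by at most $2$, and hence each regret by at most $4$. In particular, $\reg_G(S^\ell) \leq 4$.

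Assume separation, let $\ell \in I$, and let $D$ be a near-demand under $P^\ell$. Lemma~\ref{lem:steer} with $\Delta = 4$ gives $\reg_G(D) \leq 5$ and an index $\ell'$. If $\ell' \neq \ell$, then~\eqref{eq:quarter} gives
\[
    \abs{D \cap B^\ell} \quad \geq \quad \abs{D \cap G}/5 \quad \geq \quad \abs{D \cap G'}/10 \enspace ,
\]
where we used $\abs{D \cap G'} \leq \abs{D \cap G} + 1$ and $D \cap G \neq \emptyset$. Since $\reg_{G'}(D) \leq 9$, this contradicts that $G'$ is closed. So $\ell' = \ell$ and $J^\ell \in D$, and the score on sample $\ell$ is at least $1/2$.

It remains to bound $\Pr[\ell \in I]$, averaged over the signal. Condition on $P_i$, $B$ and $r_i$, and draw $e \in A_i$ uniformly. With probability $1 - 1/n \geq 1/2$ we have $J \notin A_i$. Given this, $A' = (A_i \setminus \{e\}) \cup \{J\}$ is a uniform $\alpha$-subset of $M \setminus B$, and $J$ is a uniform item of $A'$. If $G' = A' \cup B$ is closed, then $\abs{S(G') \cap A'} \geq 0.9\abs{S(G')} \geq 0.9\,a(G')$, so $J \in S(G')$ with probability at least $0.9\,a(G')/\alpha$. As $G'$ has the same conditional distribution as $G_i$, the expected average score is at least
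\begin{equation} \label{eq:closed}
    \frac{9\,\E[a_i \cdot \One(G_i \text{ is large and closed})]}{40\alpha} - \frac1n \enspace .
\end{equation}

\medskip
The best valuation for the samples scores at least the average of the two constructions. Since $\sqrt{\Gamma/k} = 1/n$, Lemma~\ref{lem:equilibrium} with~\eqref{eq:open} and~\eqref{eq:closed} gives
\[
    \E\Big[\max_{v \in \calC_i} \varphi_i(v, P_i, \omega)\Big] \quad \geq \quad \frac{\E[a_i \cdot \One(a_i \geq t)]}{48\alpha} - \frac2n \quad \geq \quad \frac{\E[a_i] - t}{48\alpha} - \frac2n \enspace .
\]
Sum over $i$ and compare with~\eqref{eq:two}.
\end{proof}

\subsection{Bounding the Welfare}

An affordable set can be much larger than a demanded set if its price is close to its value. Such a set is profitable at the next level, however, and few bidders are at the top level. This is the purpose of the levels.

\begin{lemma} \label{lem:afford}
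Choose any $v_i \in \calC_i$ and any set $S_i$ that $v_i$ can afford under $P_i$, both possibly depending on the state and all messages. Then $\E[v_i(S_i)] \leq 16\,\E[a_i] + V/n + O(1)$.
\end{lemma}
\begin{proof}
Let $U^{(r)}$ and $a^{(r)}$ be $U(G_i)$ and $a(G_i)$ for the menu $P_i$ and the coefficient $c_r$. These are independent of $r_i$, so $\E[a_i] = \sum_r \pi_r \E[a^{(r)}]$. Put $c_{-1} = U^{(-1)} = 0$, so that $c_r - c_{r-1} = 2^{-r}$ for all $r \geq 0$. Evaluating the set that attains $a^{(r)}$ at the coefficient $c_{r-1}$ shows that $U^{(r-1)} \geq U^{(r)} - 10 - 2^{-r}a^{(r)}$. Therefore
\begin{equation} \label{eq:telescope}
    U^{(r)} \quad \leq \quad \sum_{s=0}^{r} \big(2^{-s}a^{(s)} + 10\big) \enspace .
\end{equation}

Suppose that $r_i = r < L$. Since $P_i(S_i) \leq c_r\abs{S_i \cap G_i} + 2011$, we have $U^{(r+1)} \geq 2^{-r-1}\abs{S_i \cap G_i} - 2011$. Hence $v_i(S_i) \leq 2^{r+2}U^{(r+1)} + O(2^r)$. If $r_i = L$, which has probability at most $4^{-L} \leq 1/n$, then $v_i(S_i) \leq V$. Using~\eqref{eq:telescope} and $\pi_r = \pi_0 4^{-r}$,
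\begin{align*}
    \E[v_i(S_i)] \quad &\leq \quad \sum_{r=0}^{L-1} 4\pi_0 2^{-r} \sum_{s=0}^{r+1} 2^{-s}\,\E[a^{(s)}] + V/n + O(1) \\
    &\leq \quad 16\sum_{s=0}^{L} \pi_s\,\E[a^{(s)}] + V/n + O(1) \enspace . \qedhere
\end{align*}
\end{proof}

\subsection{Wrapping Up}

Choose any profile from the cells, and let $(S_1, \dots, S_n)$ be the allocation given by (W). By Lemmas~\ref{lem:small} and~\ref{lem:afford}, its expected welfare is $O(\alpha + nt) = O(\alpha)$. On the other hand, each item of $\bigcup_i A_i$ can be given to a bidder $i$ whose set $A_i$ contains it. So
\[
    \E[\OPT] \quad \geq \quad n\alpha\big(1 - (1 - 1/n)^n\big) \quad \geq \quad n\alpha/2 \enspace .
\]
Thus $n\alpha/(2\eta) - 3V = O(\alpha)$. Since $V = O(\alpha)$, we get $\eta = \Omega(n)$, which proves Theorem~\ref{thm:XOS}. \qed

\section{Hardness for Weighted Matroid Rank Valuations}

We now prove Theorem~\ref{thm:GS}. Let $\Gamma = \lfloor 2^\gamma \rfloor$, $k = m^2\Gamma$ and $b = 4\lceil \log(2km) \rceil = O(\gamma)$. Let $\lambda$ be the largest integer with $10^4\lambda^3 \leq N-1$ and $200\lambda^4 b \leq m-1$. It suffices to show that $\eta = \Omega(\lambda)$. We may therefore assume that $\lambda$ exceeds a large constant, so that $m$ is large and $\Gamma \leq 2^{m/2}$, and that $\eta \leq \lambda$ is an integer. Set
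\[
    y = \lambda b, \qquad \kappa = 100\lambda^3, \qquad n = 100\kappa, \qquad M = [\kappa b + \kappa y] \enspace .
\]

\subsection{A Hard Matroid}

A matroid \emph{realizes} the pair $R \subseteq Y$ if $R$ is independent and $\rank(Y \setminus R) \leq b$. The next lemma adapts the construction of~\cite{BalcanH11}. We give the proof because we need arbitrary subsets $R^\ell$.

\begin{lemma} \label{lem:matroid}
Let $\abs{G} = \kappa b + y$, and let $Y^1, \dots, Y^k$ be independent uniform $y$-subsets of $G$. With probability at least $1 - 1/m$, for every choice of subsets $R^\ell \subseteq Y^\ell$ there is a matroid on $G$ of rank at most $y$ that realizes all $k$ pairs $R^\ell \subseteq Y^\ell$.
\end{lemma}
\begin{proof}
For $X \subseteq [k]$, let $Y(X) = \bigcup_{\ell \in X} Y^\ell$ and $\ov(X) = y\abs{X} - \abs{Y(X)}$. We first show that with probability at least $1 - 1/m$,
\begin{equation} \label{eq:expansion}
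    \ov(X) \leq b\abs{X}/4 \qquad \text{whenever } \abs{X} \leq 4\lambda \enspace .
\end{equation}
Fix $X$ of size $s \leq 4\lambda$, and reveal its sets one item at a time. Then $\ov(X)$ counts the items that already appeared in an earlier set. Each of the $sy$ draws is such an item with conditional probability at most $4\lambda y/(\kappa b) = 1/(25\lambda)$. So $\ov(X)$ is dominated by a binomial variable of mean $sb/25$, and exceeds $sb/4$ with probability at most $(4e/25)^{sb/4} \leq 2^{-sb/4}$. A union bound gives total failure probability at most $\sum_{s \geq 1} (k2^{-b/4})^s \leq 1/m$.

Assume~\eqref{eq:expansion}. Let $H^\ell = Y^\ell \setminus R^\ell$ and $H(X) = \bigcup_{\ell \in X} H^\ell$. For $S \subseteq G$, define
\[
    \Phi(S,X) = \sum_{\ell \in X} (b - \abs{H^\ell}) + \abs{S \cup H(X)}, \qquad \rank(S) = \min\Big\{y, \min_{\abs{X} \leq 2\lambda} \Phi(S,X)\Big\} \enspace .
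\]
Shrinking the sets cannot increase their overlap, so $\sum_{\ell \in X}\abs{H^\ell} - \abs{H(X)} \leq \ov(X)$. Hence
\begin{equation} \label{eq:phi}
    \Phi(S,X) \geq 3b\abs{X}/4 + \abs{S \setminus H(X)} \qquad \text{whenever } \abs{X} \leq 4\lambda \enspace .
\end{equation}
It follows that $\rank(\emptyset) = 0$, and adding an item raises $\rank$ by $0$ or $1$. Also, $\rank(S) \leq \Phi(S,X)$ for all $\abs{X} \leq 4\lambda$, since~\eqref{eq:phi} is at least $y$ when $\abs{X} > 2\lambda$.

To check submodularity, take $S, S' \subseteq G$. If either has rank $y$, monotonicity suffices. Otherwise, let $X$ and $X'$ attain their ranks. The function $\Phi$ is a modular function plus a coverage function of the pair $(S,X)$, so
\begin{align*}
    \Phi(S,X) + \Phi(S',X') \quad &\geq \quad \Phi(S \cup S', X \cup X') + \Phi(S \cap S', X \cap X') \\
    &\geq \quad \rank(S \cup S') + \rank(S \cap S') \enspace .
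\end{align*}
Thus $\rank$ is a matroid rank function.

Finally, $\rank(H^\ell) \leq \Phi(H^\ell, \{\ell\}) = b$. For nonempty $X$ with $\abs{X} \leq 2\lambda$,
\[
    \abs{R^\ell \cap H(X)} \quad \leq \quad \abs{Y^\ell \cap Y(X \setminus \{\ell\})} \quad \leq \quad \ov(X \cup \{\ell\}) \quad \leq \quad b\abs{X}/2 \enspace .
\]
By~\eqref{eq:phi}, $\Phi(R^\ell, X) \geq \abs{R^\ell}$, and this also holds for $X = \emptyset$. So $R^\ell$ is independent.
\end{proof}

\subsection{The Hard Distribution}

For $G \subseteq M$ and weights $W \in [199]^M$, let $\calV(G,W)$ be the set of weighted rank functions with weights $W$ of matroids that have rank at most $y$ and in which all items outside $G$ are loops. The weights are positive, so such a valuation determines its matroid, and we may speak of the pairs that it realizes. Let $\calV$ be the union of these sets. Proposition~\ref{prop:menus} with $Q = 1$ and $V = 200y$ gives a menu system for $\calV$.

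Given a menu $P$ and a set $Y$, call $T \subseteq Y$ \emph{cheap} if $\abs{T} \geq 10b$ and $P(T) \leq 2\abs{T}$. By a fixed rule, choose a maximal family of pairwise disjoint cheap sets, and call them \emph{blocks}. Let $F(P,Y)$ be the set of items of $Y$ in no block. It has no cheap subset.

Divide the bidders into $\kappa$ groups of $100$. We apply Lemma~\ref{lem:equilibrium} to the following test.
\begin{enumerate}
    \item Partition $M$ uniformly at random into $B$ of size $\kappa b$ and $Y_1, \dots, Y_\kappa$ of size $y$. Draw independent uniform items $J_g \in Y_g$. Also draw an independent \emph{mode}, which is $1$ with probability $1/\lambda$ and $0$ otherwise.
    \item Independently, make each bidder \emph{light} or \emph{heavy} with equal probability. The weights $W_i$ of a light bidder are all $1$. Those of a heavy bidder are independent and uniform in $\{100, \dots, 199\}$.
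    \item The signal of bidder $i$ in group $g$ is $(B \cup Y_g, W_i)$.
    \item For this bidder, $\varphi_i(v,P,\omega)$ is the indicator of the following condition.
    \begin{itemize}
        \item If $i$ is light: $v$ realizes $F(P,Y_g) \subseteq Y_g$.
        \item If $i$ is heavy and the mode is $0$: $v$ realizes $\emptyset \subseteq Y_g$.
        \item If $i$ is heavy and the mode is $1$: $v$ is \emph{forcing}, meaning that every near-demand of $v$ under $P$ contains $J_g$ or at least $b$ items of $B$.
    \end{itemize}
\end{enumerate}
Given the signal of bidder $i$, the set $Y_g$ is a uniform $y$-subset of $B \cup Y_g$. The weights $W_i$ are independent of the partition, the items $J_g$, the mode and $P_i$. Write $F_i = F(P_i, Y_g)$ and $f_i = \E[\abs{F_i}]/y$.

Call a light bidder \emph{good} if some valuation in their cell realizes $F_i \subseteq Y_g$. Call a heavy bidder \emph{good} if some valuation in their cell realizes $\emptyset \subseteq Y_g$. Let $s_i$ be the probability that $\calC_i$ contains a forcing valuation, given that $i$ is heavy.

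\begin{lemma} \label{lem:cells}
A light bidder is good with probability at least $1 - 2/m$, and a heavy bidder is good with probability at least $1 - 4/\lambda$. Moreover, $s_i \geq (1 - f_i)/5 - 1/100$.
\end{lemma}
\begin{proof}
Fix a signal $(G,W)$ of bidder $i$. Let $P^\ell, B^\ell, Y^\ell, J^\ell$ be the components of sample $\ell$ for the group of $i$. Their distribution, jointly with the modes, does not depend on $W$. The error term of Lemma~\ref{lem:equilibrium} is $\sqrt{\Gamma/k} = 1/m$. For a light bidder, apply Lemma~\ref{lem:matroid} with $R^\ell = F(P^\ell, Y^\ell)$. With probability at least $1 - 1/m$, the resulting valuation scores $1$ on every sample. This gives the first claim.

For a heavy bidder, let $R^\ell$ be the block containing $J^\ell$ if sample $\ell$ has mode $1$ and there is such a block. Otherwise let $R^\ell = \emptyset$. Assume the event of Lemma~\ref{lem:matroid}, and let $v$ be the rank function of the resulting matroid with weights $W$. It scores $1$ on every sample of mode $0$.

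Consider a sample $\ell$ with $R^\ell = T \neq \emptyset$, and condition on all samples except for the position of $J^\ell$ in $T$. This fixes the matroid. The item $J^\ell$ is uniform in $T$, and we take $W$ to be random and independent of it. We claim that $v$ is forcing for this sample with probability at least $1/5$.

Since $P^\ell$ is monotone, the maximum profit is the maximum of $W(I) - P^\ell(I)$ over independent sets $I$. Call an item $j$ \emph{ambiguous} if the maxima over $I \ni j$ and over $I \not\ni j$ differ by at most $1$. With the other weights fixed, at most three values of $W_j$ make $j$ ambiguous. So $J^\ell$ is ambiguous with probability at most $3/100$.

If every near-demand contains at least $b$ items of $B^\ell$, then $v$ is forcing. Otherwise, take a near-demand $D$ with $\abs{D \cap B^\ell} < b$, and an independent set $I \subseteq D$ with $W(I) = v(D)$, both chosen without reference to $J^\ell$. The set $T$ is independent and cheap, so it has profit at least $98\abs{T}$. Therefore
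\[
    98\abs{T} - 1 \quad \leq \quad v(D) \quad \leq \quad 200\abs{I} \quad \leq \quad 200\big(\abs{I \cap T} + 2b\big) \enspace .
\]
As $\abs{T} \geq 10b$, we get $\abs{I \cap T} \geq \abs{T}/4$. If an item of $I$ is missing from some near-demand, then the two maxima for that item are both within $1$ of the maximum profit, so it is ambiguous. Hence $J^\ell$ lies in every near-demand with probability at least $1/4 - 3/100 \geq 1/5$, proving the claim.

Averaged over the signal, $J^\ell$ lies in a block with probability $1 - f_i$. Let $x_i$ be the probability that $i$ is good, given that $i$ is heavy. The mode is independent of the cells and menus, so Lemma~\ref{lem:equilibrium} yields
\[
    \Big(1 - \frac1\lambda\Big)x_i + \frac{s_i}{\lambda} \quad \geq \quad 1 - \frac1\lambda + \frac{1 - f_i}{5\lambda} - \frac2m \enspace .
\]
Using $s_i \leq 1$ gives $x_i \geq 1 - 4/\lambda$. Using $x_i \leq 1$ gives $s_i \geq (1 - f_i)/5 - 2\lambda/m$, and $2\lambda/m \leq 1/100$.
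\end{proof}

\begin{lemma} \label{lem:expensive}
$\sum_i f_i \geq 0.65\,n$.
\end{lemma}
\begin{proof}
Choose a forcing valuation from the cell of each heavy bidder who has one, choose the other valuations arbitrarily from their cells, and apply (F). All but one of the forcing bidders receive one of the $\kappa$ items $J_g$, or at least $b$ of the $\kappa b$ items of $B$. So there are at most $2\kappa + 1 \leq 3\kappa$ of them. Taking expectations gives $\sum_i s_i \leq 6\kappa = 0.06\,n$. By Lemma~\ref{lem:cells}, $\sum_i (1 - f_i) \leq 5(0.06 + 0.01)n$.
\end{proof}

\subsection{Wrapping Up}

For each good bidder, choose a valuation from the cell that witnesses goodness. Choose the other valuations arbitrarily from their cells. A good light bidder $i$ has value $\abs{F_i}$ for $F_i \subseteq Y_g$, and the sets $Y_g$ are disjoint. Serving the best such bidder in each group, Lemmas~\ref{lem:cells} and~\ref{lem:expensive} give
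\[
    \E[\OPT] \quad \geq \quad \frac{1}{100}\sum_i \frac{(f_i - 2/m)\,y}{2} \quad \geq \quad \kappa y/4 \enspace .
\]

Now let $(S_1, \dots, S_n)$ be the allocation given by (W). For a good light bidder,
\[
    P_i(S_i \cap F_i) \quad \leq \quad P_i(S_i) \quad \leq \quad v_i(S_i) \quad \leq \quad \abs{S_i \cap F_i} + b + \abs{S_i \cap B} \enspace .
\]
The set $S_i \cap F_i$ is not cheap, so either it has fewer than $10b$ items or its price exceeds $2\abs{S_i \cap F_i}$. In both cases $\abs{S_i \cap F_i} \leq 10b + \abs{S_i \cap B}$, and so $v_i(S_i) \leq 11b + 2\abs{S_i \cap B}$. A good heavy bidder has $v_i(S_i) \leq 200(b + \abs{S_i \cap B})$. Each bidder fails to be good with probability at most $4/\lambda$, and then has value at most $200y$. The expected welfare is therefore at most
\[
    200(nb + \abs{B}) + 800ny/\lambda \quad = \quad O(\kappa b) \enspace .
\]
Since $V = O(\kappa b)$, property (W) gives $\kappa y/(4\eta) = O(\kappa b)$. Hence $\eta = \Omega(y/b) = \Omega(\lambda)$, which proves Theorem~\ref{thm:GS}. \qed

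\section{Conclusion}

For XOS and subadditive bidders, the better of two known one-round mechanisms is optimal among deterministic DSIC mechanisms, up to a constant factor. Two questions remain.

\paragraph{Submodular and Gross Substitutes Valuations.}
Is the optimal ratio $\Theta(\sqrt{m/\gamma})$ for these classes too? We have neither proved nor refuted this. Proposition~\ref{prop:menus} and Lemma~\ref{lem:equilibrium} are available for weighted matroid rank valuations, but Lemma~\ref{lem:steer} is specific to XOS. Its clauses make an item $j^\ell$ valuable once the bidder holds $R^\ell$, even when many other items are held as well, and the resulting valuation need not be submodular. The matroids of Lemma~\ref{lem:matroid} are a weaker substitute because they need a much larger shared set $B$.

\paragraph{Truthful Mechanisms.}
We use dominant strategies only to construct the menu system, but there we use them essentially. Theorem~\ref{thm:GS} is false for mechanisms that are merely truthful, since VCG needs only polynomial communication for GS valuations~\cite{NisanS06}. Whether Theorem~\ref{thm:XOS} extends to all deterministic truthful mechanisms is open.

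\end{document}
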